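\documentclass[a4paper,11pt]{article}
\usepackage[a4paper,hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\no}[1]{\,{:}#1{:}\,}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
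\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\title{Collisional Dynamics of Extended Fermi Gases:\\ Derivation of the Linearized Quantum Boltzmann Equation\\ for All Times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider non-relativistic fermions in three dimensions with a smooth two-body interaction, in thermal equilibrium at any positive temperature and any chemical potential. We take first the thermodynamic limit and then the weak-coupling limit. The latter is a semiclassical high-density limit, in which each particle collides a finite number of times per unit of macroscopic time. We prove that the time correlations of the Wigner function converge to the solution of the linearized quantum Boltzmann equation of Nordheim, Uehling and Uhlenbeck. We also prove that quasi-particles decay exponentially, at the rate given by Fermi's golden rule. Both results hold for all macroscopic times, for the exact many-body Schr\"odinger evolution, with no assumption on the state at later times. The proof uses no graph expansion of the dynamics. It rests on an a priori space-time bound for the hierarchy of correlations, obtained from a sublinear recursion in their order.
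\end{abstract}

\tableofcontents

\section{Introduction}

A dense gas of fermions is expected to obey a closed equation for its one-particle distribution. The form of this equation depends on the range and on the strength of the interaction. To compare the possibilities, let $N$ particles move in a box $\Lambda$, at a density of order $\veps^{-3}$, according to
\begin{equation}\label{eq:HN}
i\veps\partial_\tau\psi_\tau=H_N\psi_\tau\;,\qquad H_N=\sum_{j=1}^N-\veps^2\Delta_j+\sum_{i<j}^N V_\veps(x_i-x_j)\;.
\end{equation}
The gas is called extended if $\veps$ is small but independent of the volume.

For $V_\veps=\veps^3V$ the effective dynamics is the Hartree equation. In a volume of order one this was shown in \cite{EESY,BPS}. Fresta, Porta and Schlein \cite{FPS} proved it for extended gases, for short times in the non-relativistic case and for all times in the pseudo-relativistic case. In the latter case they also treated local observables \cite{FPS2}. The Hartree equation, however, is collisionless. It conserves the entropy, and every translation invariant state is stationary. It cannot describe the relaxation of the momentum distribution, or the finite lifetime of a particle added to the gas.

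Collisions act on times of order one in the \emph{weak-coupling scaling}
\begin{equation}\label{eq:weak}
V_\veps(x)=\veps^{1/2}\,V(x/\veps)\;.
\end{equation}
Here the Wigner function is predicted to solve the quantum Boltzmann equation \cite{No,UU}
\begin{equation}\label{eq:QB}
\begin{split}
(\partial_\tau+2p_1\cdot\nabla_x)f_1=\pi\int\frac{dp_2\,dp_3}{(2\pi)^6}\,&\big|\hat V(p_1-p_3)-\hat V(p_1-p_4)\big|^2\,\delta(p_3^2+p_4^2-p_1^2-p_2^2)\\
&\times\big(f_3f_4\tilde f_1\tilde f_2-f_1f_2\tilde f_3\tilde f_4\big)\;,
\end{split}
\end{equation}
where $p_4=p_1+p_2-p_3$, $f_j=f(\tau,x,p_j)$ and $\tilde f=1-f$.

The derivation of \eqref{eq:QB} from \eqref{eq:HN} is a long-standing problem. Terms of the perturbation series were analyzed in \cite{Hu,HL,BCEP}. The equation was obtained in \cite{ESY} assuming that the state remains approximately quasi-free, and in \cite{CH} under a regularity hypothesis on the many-body solution. A collision operator was identified in \cite{CC} in the leading correction to the dynamics near the Fermi ball. Lukkarinen and Spohn \cite{LS1} proposed to study time correlations in thermal equilibrium. They predicted exponential decay for the one-particle Green function, and the linearization of \eqref{eq:QB} for correlations of the momentum distribution.

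Complete proofs of kinetic limits are available for other systems. A single quantum particle in a random potential or in a phonon field obeys a linear Boltzmann equation \cite{Sp,EY,Er}. For the classical nonlinear Schr\"odinger equation, the decay of the equilibrium field correlation was proved in \cite{LS2}, on lattices of dimension at least four and for short kinetic times, and the wave kinetic equation was derived in \cite{DH1,DH2}. For hard spheres, the linearized Boltzmann equation was derived for all times in \cite{BGSS}, and the nonlinear equation for long times in \cite{DHM}.

In this paper we prove both predictions of \cite{LS1}, for fermions in the continuum with the Hamiltonian \eqref{eq:HN}, \eqref{eq:weak}. Theorem \ref{thm:main} shows that the equilibrium time correlations of the Wigner function converge to the solution of \eqref{eq:QB} linearized at the Fermi--Dirac distribution. Theorem \ref{thm:life} gives the decay of quasi-particles. As in \cite{FPS}, the volume is sent to infinity before $\veps\to0$. The macroscopic time is arbitrary, and the interaction has no momentum cutoff. To the best of our knowledge, this is the first unconditional derivation of a Boltzmann equation, on the kinetic time scale, from the Schr\"odinger dynamics of a gas of interacting fermions. We do not derive the nonlinear equation far from equilibrium. Nor do we treat collisions in the scaling of \cite{FPS}, where they are expected to matter only at times of order $\veps^{-3}$.

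Let us describe the method, in microscopic units, where the coupling is $\lambda=\veps^{1/2}$ and times are of order $\lambda^{-2}$. We test the evolved perturbation against Wick polynomials of degree $n$, and obtain a hierarchy of vectors $\Xi_n(t)$. The invariance of the Gibbs state gives $\|\Xi_n(t)\|\le C^n$ at all times. The equation for $\Xi_n$ contains $\lambda\,\Xi_{n+2}$, restricted to configurations in which three arguments are close to each other. Let $I_n$ be the $L^2$ norm in time of this restriction of $\Xi_n$, over an interval of length $\lambda^{-2}$. Trivially $I_n\le C^n\lambda^{-1}$. Kato smoothing and the Duhamel formula bound $I_n$ linearly by $I_{n+2}$, which does not improve on this. However, we can restart the Duhamel formula as often as we like, because $\|\Xi_n(t)\|$ is bounded. Optimizing the number of restarts, we find
\begin{equation}\label{eq:idea}
I_n^2\le C^n(1+I_{n+2})\;.
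\end{equation}
After about $\log|\log\lambda|$ iterations the factor $\lambda^{-1}$ has disappeared, and $I_n\le C^n$. This bound is the main new ingredient. It allows us to cut the hierarchy at an order that does not depend on $\lambda$, and what remains is a few-body scattering problem.

Several tools come from earlier work. Wick polynomials for non-Gaussian states were used in kinetic theory in \cite{LM}. The smoothing estimates follow Kato \cite{Ka} and Iorio and O'Carroll \cite{IO}. A priori $L^2$ bounds and duality play a central role in \cite{BGSS,BDJ}, and self-improving estimates of a related kind appear in the theory of rough drivers \cite{BG}. Our approximate evolution is built recursively in the degree, in the spirit of \cite{CGT}. The idea of a truncation level that grows with time is taken from \cite{BGS}.

The results are stated in Section \ref{sec:main}. Section \ref{sec:fock} sets up the hierarchy. In Section \ref{sec:proof} we deduce the results from the a priori bound, which is proved in Section \ref{sec:apriori}, and from the properties of the approximate evolution, which are proved in Section \ref{sec:approx}. Appendix \ref{app:cluster} contains the static estimates on the Gibbs state.

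\section{Main Result}\label{sec:main}

From now on lengths and times are measured in units of $\veps$, and $\lambda=\veps^{1/2}$. The macroscopic time $\tau$ corresponds to $t=\tau/\lambda^2$. We work on the torus $\Lambda=\R^3/L\mathbb Z^3$ with $L\ge1$. Sums over momenta run over $(2\pi/L)\mathbb Z^3$, and Schwartz functions on $\R^3$ are identified with their periodizations. We write $\hat V(p)=\int dx\,e^{-ip\cdot x}V(x)$ and $\jp{x}=(1+x^2)^{1/2}$.

\begin{assumption}[Assumptions on the Potential]\label{ass:V}
The potential $V\in\cS(\R^3)$ is real and even. Moreover, either $V\ge0$ and $V(0)>0$, or $\hat V\ge0$ and $\hat V(0)>0$.
\end{assumption}

On the fermionic Fock space over $L^2(\Lambda)$ we consider
\[
H=\int dx\,\nabla a_x^*\nabla a_x+\frac\lambda2\int dx\,dy\,V(x-y)\,a_x^*a_y^*a_ya_x\;,\qquad \lambda>0\;.
\]
We set $X(t)=e^{itH}Xe^{-itH}$. We fix $\beta>0$ and $\mu\in\R$, and we denote by $\omega$ the Gibbs state, whose density matrix is proportional to $e^{-\beta(H-\mu\mathcal N)}$. The operator $a_p$ annihilates the normalized plane wave of momentum $p$.

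Let $f(p)=(1+e^{\beta(p^2-\mu)})^{-1}$ and $\tilde f=1-f$. For momenta with $p_1+p_2=p_3+p_4$ we write $f_j=f(p_j)$ and
\begin{equation}\label{eq:VTO}
\begin{gathered}
\cV=\hat V(p_1-p_3)-\hat V(p_1-p_4)\;,\qquad \Omega=p_3^2+p_4^2-p_1^2-p_2^2\;,\\
\Theta=f_2\tilde f_3\tilde f_4+\tilde f_2f_3f_4\;.
\end{gathered}
\end{equation}
Inserting $f+f\tilde fh$ in \eqref{eq:QB} and keeping the first order in $h$, one finds the linearized collision operator
\begin{equation}\label{eq:L}
(\cL h)(p_1)=\pi\int\frac{dp_2\,dp_3}{(2\pi)^6}\,\cV^2\,\Theta\,\delta(\Omega)\,(h_1+h_2-h_3-h_4)\;.
\end{equation}
We will see in Section \ref{sec:approx} that $\cL$ extends from $C_c^\infty(\R^3)$ to a bounded operator on $L^2(\jp{p}^{-8}dp)$.

Our observables are the fluctuations of the Wigner function on the macroscopic length scale $\ell\ge1$. Let $h\in\cS(\R^3\times\R^3)$, let $\hat h(\xi,p)$ be its Fourier transform in $x$, and let $R=\ell/\lambda^2$. We define
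\begin{equation}\label{eq:O}
\cO_\ell(h)=\frac{R^{3/2}}{L^3}\sum_{k,p}\hat h(Rk,p+k/2)\,\big(a^*_{p+k}a_p-\omega(a^*_{p+k}a_p)\big)\;.
\end{equation}
This is the centered second quantization of the operator with Weyl symbol $R^{-3/2}h(x/R,p)$. Its variance is of order one.

\begin{theorem}[Main Result: Linearized Quantum Boltzmann Equation]\label{thm:main}
Let $V$ satisfy Assumption \ref{ass:V}, and let $\beta>0$, $\mu\in\R$. Let $g,h\in\cS(\R^3\times\R^3)$, and let $h_\tau$ be the solution in $L^2(\jp{p}^{-8}dx\,dp)$ of
\begin{equation}\label{eq:LB}
\partial_\tau h_\tau=2\ell^{-1}p\cdot\nabla_xh_\tau-\cL h_\tau\;,\qquad h_0=h\;.
\end{equation}
Then, for every $T>0$,
\begin{equation}\label{eq:main}
\lim_{\lambda\to0}\ \sup_{\substack{0\le\tau\le T\\ \ell\ge1}}\ \limsup_{L\to\infty}\ \bigg|\,\omega\Big(\cO_\ell(g)^*\,\cO_\ell(h)(\tau/\lambda^2)\Big)-\int\frac{dx\,dp}{(2\pi)^3}\,f\tilde f\;\overline{g}\,h_\tau\bigg|=0\;.
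\end{equation}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] For real $g,h$, the real part of the correlation in \eqref{eq:main} is a linear response. It is the derivative at $z=0$ of the expectation of $\cO_\ell(h)(\tau/\lambda^2)$ in the perturbed state $\omega(B_z\,\cdot\,B_z)$, with $B_z=1+\frac z2\cO_\ell(g)$. Equation \eqref{eq:LB} is written for the observable, which explains the sign of the transport term.
\item[(ii)] The case $\ell=1$ describes observables localized in a macroscopic volume of order one. The limit $\ell\to\infty$ gives the homogeneous equation. The operator $\cL$ is non-negative on $L^2(f\tilde f\,dp)$, so $e^{-\tau\cL}$ converges as $\tau\to\infty$ to the projection on the collision invariants. In this sense the theorem proves irreversible relaxation.
\item[(iii)] The temperature and the chemical potential are arbitrary, but they are fixed as $\lambda\to0$. The proof gives no rate of convergence.
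\end{itemize}
\end{remark}

Our second result concerns a particle added to the gas. Let $\gamma(p)=\omega(a_p^*a_p)$ be the momentum distribution of the interacting state, and define
\begin{align}
e(p)&=p^2+\frac\lambda{L^3}\sum_q\big(\hat V(0)-\hat V(p-q)\big)\gamma(q)\;,\label{eq:e}\\
\nu(p_1)&=\frac12\int_0^\infty du\int\frac{dp_2\,dp_3}{(2\pi)^6}\,\cV^2\,\Theta\,e^{iu\Omega}\;.\label{eq:nu}
\end{align}
Thus $e$ is the Hartree--Fock dispersion, and $2\operatorname{Re}\nu=\pi(2\pi)^{-6}\int\cV^2\Theta\,\delta(\Omega)\ge0$ is the golden rule rate.

\begin{theorem}[Main Result: Lifetime of Quasi-Particles]\label{thm:life}
Under the assumptions of Theorem \ref{thm:main}, for every $T>0$,
\[
\lim_{\lambda\to0}\ \sup_{\substack{0\le\tau\le T\\ g,h}}\ \limsup_{L\to\infty}\ \bigg|\,\omega\Big(a(g)\,a^*(h)(\tau/\lambda^2)\Big)-\int\frac{dp}{(2\pi)^3}\,\tilde f\;e^{i\tau e/\lambda^2-\tau\nu}\;\overline{\hat g}\,\hat h\bigg|=0\;,
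\]
where the supremum is over $g,h\in\cS(\R^3)$ with $\|g\|_2,\|h\|_2\le1$.
\end{theorem}

\section{Fock Space Representation}\label{sec:fock}

We represent the Heisenberg evolution on an auxiliary Fock space, whose particles are the arguments of polynomials in $a$ and $a^*$. In Sections \ref{sec:fock} and \ref{sec:apriori} constants depend only on $V,\beta,\mu$, and $\lambda$ is small.

\subsection{Wick Polynomials}

Let $\phi_x^\pm$ be Grassmann variables, with left derivatives $\partial_x^\pm$. Given a polynomial $F$ in these variables, we move all $\phi^+$ to the left and replace $\phi_x^+,\phi_x^-$ by $a_x^*,a_x$. We call the resulting operator $\no{F}$. Since $\omega$ is gauge invariant,
\begin{equation}\label{eq:K}
\omega(\no{F})=(e^{\cK}F)(0)\;,\qquad \cK=\sum_{j\ge1}\frac1{(j!)^2}\int\kappa_j(x;y)\,\partial^-_{y_1}\cdots\partial^-_{y_j}\partial^+_{x_j}\cdots\partial^+_{x_1}\;,
\end{equation}
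where $\kappa_j$ is the truncated $2j$-point function, or cumulant. The Fourier transform of $\kappa_1$ is the even function $\gamma$. For a translation invariant function $k$ on $\Lambda^m$, let
\[
|k|_M=\max_{|\alpha_1|,\dots,|\alpha_m|\le M}\int dx_2\cdots dx_m\,\big(1+\operatorname{diam}\{x_1,\dots,x_m\}\big)^M\,\big|\partial_{x_1}^{\alpha_1}\cdots\partial_{x_m}^{\alpha_m}k\big|\;.
\]

\begin{proposition}[Clustering of the Gibbs State]\label{prp:cluster}
Let $\kappa_1^0$ be the two-point function at $\lambda=0$. For every $M$ there exist $\lambda_M,C_M>0$ such that, for $\lambda\le\lambda_M$, $L\ge1$ and $j\ge1$,
\[
\big|\kappa_j-\delta_{j1}\kappa_1^0\big|_M\le\lambda\,C_M^j\,(j!)^2\;.
\]
\end{proposition}

The proof is given in Appendix \ref{app:cluster}. We use the proposition with $M=40$. It implies that $\gamma-f$ is bounded by $C\lambda\jp{p}^{-30}$, and that the Fourier transform of $\kappa_j$, $j\ge2$, is bounded by
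\begin{equation}\label{eq:kdecay}
\lambda\,C^j(j!)^2\prod_{i=1}^{2j}\jp{p_i}^{-30}\;.
\end{equation}

The \emph{Wick polynomial} with symbol $F$ is $W(F)=\no{e^{-\cK}F}$. By \eqref{eq:K}, $\omega(W(F))=F(0)$. To measure symbols, let $\fk=L^2(\Lambda\times\{+,-\})$ and let $\cH_n$ be the antisymmetric subspace of $\fk^{\otimes n}$. The factors are called \emph{legs}. The leg $j$ has position $x_j$, momentum $q_j=-i\nabla_{x_j}$ and type $\sigma_j=\pm$. Let $J$ be the Fourier multiplier on $\fk$ with $J_+=1$ and $J_-(q)=\jp{q}^{-4}$. We identify $F\in\cH_n$ with the polynomial
\[
\frac1{\sqrt{n!}}\sum_{\sigma_1,\dots,\sigma_n}\int dx_1\cdots dx_n\,\big((J^{-1})^{\otimes n}F\big)(x,\sigma)\,\phi_{x_1}^{\sigma_1}\cdots\phi_{x_n}^{\sigma_n}\;.
\]
The weight $J$ reflects the fact that there are few particles of large momentum to annihilate.

A \emph{vertex} with $s$ incoming and $r$ outgoing legs is a translation invariant operator $\fk^{\otimes s}\to\fk^{\otimes r}$. It is a direct integral over the total momentum $P$, so its norm is at most the supremum over $P$ of the Hilbert--Schmidt norms of the fibers. A monomial with $r$ fields to the left of $s$ derivatives acts on $\cH_n$ by applying a vertex to the first $s$ legs, antisymmetrizing, and multiplying by a factor of at most $(n+r)^{(r+s)/2}$.

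\begin{lemma}[Scalar Products of Wick Polynomials]\label{lem:gram}
Let $\mathfrak c$ be the multiplier on $\fk$ with $\mathfrak c_+=1-\gamma$ and $\mathfrak c_-=\jp{q}^8\gamma$. For $F\in\cH_n$ and $G\in\cH_{n'}$, with $n,n'\ge1$,
\begin{equation}\label{eq:gram}
\Big|\omega\big(W(G)^*W(F)\big)-\delta_{nn'}\langle G,\mathfrak c^{\otimes n}F\rangle\Big|\le\lambda\,\big(C(n+n')\big)^{C(n+n')}\,\|G\|\,\|F\|\;.
\end{equation}
\end{lemma}

\begin{proof}
We normal order the product and apply \eqref{eq:K}. The two factors $e^{-\cK}$ cancel exactly the cumulants whose legs all belong to the same polynomial. What remains is a sum over the partitions of the $n+n'$ legs into even blocks, each of which meets both $G$ and $F$. A block of two legs gives the bounded operator $\mathfrak c$, where the term $1$ in $\mathfrak c_+$ comes from the anticommutation relations. The partitions into pairs therefore add up to $\delta_{nn'}\langle G,\mathfrak c^{\otimes n}F\rangle$. By \eqref{eq:kdecay}, a block of $2j\ge4$ legs is a vertex of norm at most $\lambda C^j(j!)^2$. There are at most $(n+n')^{n+n'}$ partitions.
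\end{proof}

In particular, $W$ extends to a bounded map from $\cH_n$ to the completion of the operators in the norm $\omega(X^*X)^{1/2}$. The evolution is an isometry for this norm. Setting $n_*=|\log\lambda|^{1/2}$, we have $\lambda(Cn)^{Cn}\le\lambda^{1/2}$ for $n\le n_*$, and hence
\begin{equation}\label{eq:static}
\omega\big(W(F)^*W(F)\big)^{1/2}\le C^n\|F\|\;,\qquad F\in\cH_n\;,\quad n\le n_*\;.
\end{equation}

\subsection{The Generator}

Left multiplication of $\no{F}$ by $a_x^*$ and $a_x$ acts on $F$ as $\phi_x^+$ and $\phi_x^-+\partial_x^+$. Right multiplication acts, up to the parity of $F$, as $\phi_x^+-\partial_x^-$ and $\phi_x^-$. It follows that $i[H,\no{F}]=\no{\cD F}$, with
\[
\cD=i\sum_{\sigma=\pm}\sigma\bigg[\int dx\,\phi_x^\sigma(-\Delta_x)\partial_x^\sigma+\lambda\int dx\,dy\,V(x-y)\Big(\phi_y^+\phi_y^-\phi_x^\sigma\partial_x^\sigma+\frac12\phi_x^\sigma\phi_y^\sigma\partial_y^\sigma\partial_x^\sigma\Big)\bigg]\;.
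\]
Therefore $i[H,W(F)]=W(\cG F)$, where $\cG=e^{\cK}\cD e^{-\cK}$. The terms of $\cG$ are obtained by inserting some of the fields of $\cD$ into cumulants, whose other legs become derivatives. The terms with no field left add up to zero, because
\[
(\cG F)(0)=\omega\big(i[H,W(F)]\big)=0\qquad\text{for all }F\;.
\]
We write the remaining terms as
\begin{equation}\label{eq:G}
\cG=i\cE+\lambda\,(\cB+\cQ+\cM+\cR)\;.
\end{equation}
The first four terms involve no cumulant other than $\kappa_1$, and $\cR$ collects all terms with some $\kappa_j$, $j\ge2$. The first four are computed with the usual Wick rule. We list them, omitting the weights $J$.

The term with one field and one derivative is $\cE=\sum_j\sigma_je(q_j)$, with $e$ as in \eqref{eq:e}. The \emph{branching} operator $\cB$ turns one leg into three, and the \emph{merging} operator $\cM$ turns three legs into one. Writing $\phi_j^+,\phi_j^-$ for the symbols of $a_{p_j}^*,a_{p_j}$, they are determined by
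\begin{equation}\label{eq:BM}
\cB\,\phi_1^+=\frac i{2L^3}\sum_{p_2,p_3}\cV\,\phi_3^+\phi_4^+\phi_2^-\;,\qquad \cM\,\phi_3^+\phi_4^+\phi_2^-=\frac i{L^3}\,\cV\,\Theta_\gamma\,\phi_1^+\;,
\end{equation}
and by the Hermitian conjugate relations. Here $\Theta_\gamma$ is defined as $\Theta$, with $\gamma$ in place of $f$. Its two terms are the triple contractions in the two products forming the commutator. On three legs of the same type $\cM$ vanishes. Finally, $\cQ=\sum_{i<j}\cQ_{ij}$ preserves the number of legs. On two legs of the same type $\sigma$,
\begin{equation}\label{eq:Q1}
\cQ_{12}=i\sigma V(x_1-x_2)\big(1-\gamma(q_1)-\gamma(q_2)\big)\;.
\end{equation}
On two legs of types $(+,-)$ and total momentum $P$, it has the integral kernel
\begin{equation}\label{eq:Q2}
i\big(\hat V(q_2'-q_2)-\hat V(P)\big)\big(\gamma(P-q_2)-\gamma(q_2)\big)\;,
\end{equation}
where $q_2$ is incoming and $q_2'$ is outgoing. All these operators conserve the total momentum and the charge $\sum_j\sigma_j$.

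\subsection{The Hierarchy in Infinite Volume}

Fix $\lambda$ and a sequence $L\to\infty$. By Proposition \ref{prp:cluster} and Rellich's theorem, all $\kappa_j$ converge along a subsequence. In the limit, the bounds on $\gamma-f$ and \eqref{eq:kdecay} also hold for the derivatives up to order five. From now on $\fk$, $\cH_n$, $e$ and $\cG$ denote the objects on $\R^3$. The function $e(p)-p^2$ is $O(\lambda)$, together with each of its derivatives.

For a pair of legs $i,j$ and a triple of legs $\alpha$ we define the localization operators
\[
w_{ij}=\jp{x_i-x_j}^{-2}\;,\qquad w_\alpha=\Big(1+\sum_{\substack{i,j\in\alpha\\ i<j}}|x_i-x_j|^2\Big)^{-1}\;.
\]
Then $w_\alpha\le w_{ij}$ for $i,j\in\alpha$. We also set
\[
c_{ij}=\begin{cases}w_{ij}&\text{if }\sigma_i=\sigma_j\;,\\ w_{ij}\,\min(1,|q_i+q_j|)^{1/2}&\text{if }\sigma_i\ne\sigma_j\;.\end{cases}
\]
The two factors in the second line commute. The extra factor is needed because two legs of opposite type and zero total momentum have the same velocity, and never separate.

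\begin{lemma}[Locality of the Vertices]\label{lem:vert}
Let $b$ and $m$ be the vertices of $\cB$ and $\cM$. Then $w_{123}^{-1}b$ and $m\,w_{123}^{-1}$ are bounded, uniformly in $\lambda$. Moreover, $\cQ_{ij}=c_{ij}\widetilde\cQ_{ij}c_{ij}$ with $\|\widetilde\cQ_{ij}\|\le C$. The operator $\cR$ maps $\cH_n$ to $\bigoplus_{1\le n'\le n-2}\cH_{n'}$. For $F\in\cH_n$, $n\ge3$,
\begin{equation}\label{eq:vert}
\|\cB^*F\|+\|\cM F\|\le Cn^2\|w_{123}F\|\;,\qquad \|\cR F\|\le\lambda(Cn)^{Cn}\|w_{123}F\|\;.
\end{equation}
\end{lemma}

\begin{proof}
In a fiber of total momentum $P$, the weights $w^{-1}$ are second order differential operators in the relative momenta. It is thus enough to check that the fiber kernels and their derivatives are square integrable, uniformly in $P$. We use that $J_\sigma(q+k)/J_\sigma(q)\le C\jp{k}^4$.

The vertex $b$ maps a leg of type $\sigma$ to legs of types $(\sigma,+,-)$. Up to a constant factor, its kernel is
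\begin{equation}\label{eq:b}
i\sigma\,\hat V(q_2+q_3)\,\jp{q_3}^{-4}\,J_\sigma(q_1)/J_\sigma(P)\;,\qquad P=q_1+q_2+q_3\;,
\end{equation}
which has the required property. For $m$, consider the term $\hat V(p_1-p_3)\Theta_\gamma$ in \eqref{eq:BM}; the other term is symmetric. We have $p_1-p_3=p_4-p_2$, and each summand of $\Theta_\gamma$ contains $\gamma(p_2)$ or $\gamma(p_4)$. So the kernel decays in both $p_2$ and $p_4$, fast enough to absorb the weights $J$.

The kernel \eqref{eq:Q2}, multiplied by $J_-(q_2')/J_-(q_2)$, has $L^2$ norm at most $C\min(1,|P|)$, because $\gamma$ is even. The same holds for its derivatives. For \eqref{eq:Q1} we commute the weights $w_{12}^{-1}$ towards $V$, which only differentiates the Fourier multipliers. We then use that multiplication by a Schwartz function of $x_1-x_2$ is bounded on the Sobolev space defined by $J$.

A term of $\cR$ has one or two outgoing legs and at least three incoming legs. Its kernel is a product of $\hat V$ and at most two cumulants, with at most one internal momentum integral. By \eqref{eq:kdecay} it carries a factor $\lambda$. It decays like a high power in the momentum of every leg, with one of two possible exceptions. The first is a pair $\phi_x^\sigma\partial_x^\sigma$ of $\cD$ that is left untouched. Then the kernel decays in the difference of the two momenta, and we parametrize the fiber by the momenta of the other legs. The second is an untouched pair $\phi_y^+\phi_y^-$. Then the kernel decays in the sum of the two momenta, and $J$ provides a factor $\jp{q}^{-4}$, as in \eqref{eq:b}. These exceptions cannot occur together, since at least one field is absorbed. In all cases the kernel and its derivatives are square integrable. Only cumulants with at most $n+2$ legs contribute on $\cH_n$, which gives \eqref{eq:vert}.
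\end{proof}

Let $A$ be an operator, depending on $L$ and $\lambda$, with $\omega(A^*A)\le1$. In finite volume we define $\Xi_n(t)\in\cH_n$, for $n\ge1$, by
\begin{equation}\label{eq:Xi}
\langle\Xi_n(t),F\rangle=\omega\big(A^*\,W(F)(t)\big)\;.
\end{equation}
By Lemma \ref{lem:gram} these vectors are bounded uniformly in $L$ and $t$. If $F$ has finitely many Fourier modes, then $W(F)$ is bounded, $[H,W(F)]$ is bounded relative to $\mathcal N+1$, and $\partial_t\langle\Xi(t),F\rangle=\langle\Xi(t),\cG F\rangle$.

To pass to the limit, we view functions of the discrete momenta as step functions on $\R^{3n}$. Let $F$ be smooth and compactly supported in momentum space. The decay of the kernels found above implies, by dominated convergence, that the finite-volume version of $\cG F$ converges in norm to $\cG F$. By the Arzel\`a--Ascoli theorem, along a further subsequence, every $\Xi_n(t)$ converges weakly, locally uniformly in $t$. The limit is a mild solution of
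\begin{equation}\label{eq:hier}
\partial_t\Xi_n=-i\cE\,\Xi_n+\lambda\,\cQ^*\Xi_n+\lambda\,\cB^*\Xi_{n+2}+\lambda\sum_{n'\le n-2}\big[(\cM+\cR)^*\Xi_{n'}\big]_n\;,
\end{equation}
where $[\,\cdot\,]_n$ is the component in $\cH_n$. By \eqref{eq:static} and the invariance of $\omega$,
\begin{equation}\label{eq:Xibd}
\sup_{t\in\R}\|\Xi_n(t)\|\le C^n\;,\qquad n\le n_*\;.
\end{equation}
We will use only \eqref{eq:hier}, \eqref{eq:Xibd} and the value of $\Xi(0)$. No uniqueness of the limit is needed.

\section{Proof of the Main Result}\label{sec:proof}

The proof combines an a priori bound on $\Xi$ with an approximate solution of $\partial_tF=\cG F$.

\subsection{The Two Ingredients}

\begin{theorem}[A Priori Space-Time Bound]\label{thm:apriori}
There exists $K>0$ with the following property. For every $n$, for $\lambda$ small enough depending on $n$, and for every time interval $I$ of length at most $\lambda^{-2}$,
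\begin{align}
\|w_{123}\,\Xi_n\|_{L^2(I)}&\le K^n&&(n\ge3)\;,\label{eq:ap1}\\
\|c_{12}\,\Xi_n\|_{L^2(I)}&\le K^n|\log\lambda|&&(n\ge2)\;.\label{eq:ap2}
\end{align}
\end{theorem}

This is proved in Section \ref{sec:apriori}. To define the approximate solution, we treat the two main theorems together. It is enough to consider a sequence $\lambda\to0$, along which $\tau\in[0,T]$ and $\ell$ may vary, and, for each $\lambda$, a sequence $L\to\infty$ as above. We may assume that $\ell^{-1}$ converges to some $\vartheta\in[0,1]$.

For Theorem \ref{thm:life} we set $n_0=1$ and $A=a^*(g)$, and we let $F_1(0)$ be the symbol of $a^*(h)$. The functions $g,h$ may vary with $\lambda$. For Theorem \ref{thm:main} we set $n_0=2$ and $A=\cO_\ell(g)$, where we normalize $g$ so that $\omega(A^*A)\le1$, and we let $F_2(0)$ be the symbol of $\cO_\ell(h)$.

In the second case we need some notation. Let $\mathfrak X=L^2(\jp{p}^{-8}(2\pi)^{-3}dx\,dp)$. For $h\in\mathfrak X$, let $\iota h$ be the symbol of the second quantization of $R^{-3/2}h(x/R,-i\nabla)$, with $x$ to the left of the derivatives. The map $\iota$ is unitary from $\mathfrak X$ onto the subspace of $\cH_2$ with zero charge. The variable $p$ is the momentum of the annihilated particle, and the total momentum of the two legs is $\xi/R$. Moreover, $F_2(0)=\iota h^R$, where $\hat h^R(\xi,p)=\hat h(\xi,p+\xi/2R)$.

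We define damping operators by
\[
\Gamma_2=\iota\,\cL\,\iota^{-1}\;,\qquad \Gamma_n=\sum_{j=1}^n\nu_{\sigma_j}(q_j)\quad(n\ne2)\;,\qquad\nu_+=\nu\;,\quad\nu_-=\overline\nu\;.
\]
We will see in Section \ref{sec:approx} that $\nu$ is bounded, so that $\|\Gamma_n\|\le Cn$. Let $0=\tau_{n_0+2}\le\tau_{n_0+4}\le\dots$ be macroscopic times, independent of $\lambda$, to be chosen below. Set $t_n=\tau_n/\lambda^2$. For $n=n_0,n_0+2,\dots$ we define $F_n(t)\in\cH_n$ by
\begin{equation}\label{eq:F}
\begin{aligned}
\partial_tF_{n_0}&=(i\cE-\lambda^2\Gamma_{n_0})F_{n_0}\;,\\
\partial_tF_{n}&=(i\cE-\lambda^2\Gamma_{n})F_{n}+\lambda\,\cB F_{n-2}\qquad\text{for }t>t_n\;,\quad n>n_0\;,
\end{aligned}
\end{equation}
with $F_n(t)=0$ for $t\le t_n$ and $n>n_0$. Thus degree $n$ is switched on at time $t_n$.

The lowest component is the kinetic evolution. For $n_0=1$ this is clear. For $n_0=2$, the function $h_\tau^\lambda=\iota^{-1}F_2(\tau/\lambda^2)$ evolves with the generator
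\[
i\lambda^{-2}\big(e(p+\xi/R)-e(p)\big)-\cL\;.
\]
The first term is a multiplier, which converges pointwise to $2i\vartheta\,p\cdot\xi$. The second is bounded. By the Dyson series, $h_\tau^\lambda$ converges in $\mathfrak X$, uniformly on $[0,T]$, to the solution of \eqref{eq:LB} with $\vartheta$ in place of $\ell^{-1}$. The same holds for $h_\tau$. Hence
\begin{equation}\label{eq:hconv}
\sup_{\tau\le T}\|h_\tau^\lambda-h_\tau\|_{\mathfrak X}\to0\;.
\end{equation}

\begin{proposition}[Properties of the Approximate Evolution]\label{prp:approx}
Fix $T$, $n$ and the times $\tau_k$ for $k\le n+2$. The following holds.
\begin{itemize}
\item[(i)] For $0\le t\le T/\lambda^2$ we have $\|F_n(t)\|\le C_{n,T}$. If $n\ge2$, then $\|c_{12}F_n(t)\|\le C_{n,T}\lambda$. If $n\ge3$, then $\|w_{123}F_n(t)\|\le C_{n,T}\lambda$.
\item[(ii)] As $\lambda\to0$,
\[
\lambda\int_{t_{n+2}}^{T/\lambda^2}dt\,\big\|\cM F_{n+2}(t)+\lambda\,\Gamma_nF_n(t)\big\|\to0\;.
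\]
\item[(iii)] Let $y_n(\tau)=\limsup_{\lambda\to0}\|F_n(\tau/\lambda^2)\|^2$. There is a constant $C_1$, depending only on $V$, such that
\[
y_{n+2}(\tau)\le C_1n\int_{\tau_{n+2}}^\tau d\tau'\,y_n(\tau')\;,\qquad n\ge3\;,\quad\tau_{n+2}\le\tau\le T\;.
\]
\end{itemize}
\end{proposition}

This is proved in Section \ref{sec:approx}. Part (ii) says that the merging of legs produces exactly the damping that we have inserted by hand.

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:life}}

Let $F=\sum_nF_n$, and let $N=N(t)$ be the highest degree that is switched on at time $t$. By \eqref{eq:G} and \eqref{eq:F},
\begin{equation}\label{eq:res}
(\cG-\partial_t)F=\lambda\sum_{n<N}\big(\cM F_{n+2}+\lambda\Gamma_nF_n\big)+\lambda\sum_{n\le N}(\cQ+\cR)F_n+\big(\lambda\,\cB F_N+\lambda^2\Gamma_NF_N\big)\;.
\end{equation}
With $t_*=\tau/\lambda^2$, the hierarchy gives
\begin{equation}\label{eq:dual}
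\langle\Xi(t_*),F(0)\rangle-\langle\Xi(0),F(t_*)\rangle=\int_0^{t_*}dt\,\big\langle\Xi(t_*-t),(\cG-\partial_t)F(t)\big\rangle\;.
\end{equation}
The first term on the left is the correlation that we want to compute.

\step{Part 1: The small terms.} Suppose that only finitely many degrees are switched on before time $T$. The first sum in \eqref{eq:res} contributes $o(1)$ to \eqref{eq:dual}, by \eqref{eq:Xibd} and Proposition \ref{prp:approx}(ii). By \eqref{eq:vert} and Proposition \ref{prp:approx}(i), $\|\lambda\cR F_n\|=O(\lambda^3)$, so these terms contribute $O(\lambda)$. For $\cQ$ we use Lemma \ref{lem:vert}, antisymmetry and \eqref{eq:ap2}:
\[
\lambda\int_0^{t_*}dt\,|\langle\Xi_n,\cQ F_n\rangle|\le Cn^2\lambda\,\|c_{12}\Xi_n\|_{L^2(0,t_*)}\|c_{12}F_n\|_{L^2(0,t_*)}\le C_{n,T}\,\lambda|\log\lambda|\;.
\]

\step{Part 2: The truncation error.} We divide $[0,T]$ into intervals $\Delta_j=[(j-1)\delta,j\delta]$ with $\delta\le1$. Set $N_0=n_0+2$. Given $N_{j-1}$, let $N_j=N_{j-1}+2k_j$, with $k_j\ge1$ to be chosen, and set
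\[
\tau_n=(j-1)\delta\qquad\text{for }N_{j-1}<n\le N_j\;.
\]
The highest degree during $\Delta_j$ is then $N=N_j$. By \eqref{eq:vert}, \eqref{eq:ap1} and the Cauchy--Schwarz inequality,
\[
\lambda\int_{\Delta_j/\lambda^2}dt\,|\langle\cB^*\Xi_{N+2},F_N\rangle|\le CN^2K^{N+2}\bigg(\int_{\Delta_j}d\tau'\,\|F_N(\tau'/\lambda^2)\|^2\bigg)^{1/2}\;.
\]
The term $\lambda^2\Gamma_NF_N$ obeys a bound of the same form, by \eqref{eq:Xibd}. As $\lambda\to0$, the contribution of $\Delta_j$ to the last bracket in \eqref{eq:res} is therefore at most
\begin{equation}\label{eq:trunc}
K_1^{N_j}\sup_{\Delta_j}y_{N_j}^{1/2}\;,
\end{equation}
where $K_1$ depends only on $V,\beta,\mu$.

The number $Y_j=\sup_{[0,T]}y_{N_{j-1}}$ is finite and does not depend on $k_j$. Applying Proposition \ref{prp:approx}(iii) $k_j$ times, we find
\[
\sup_{\Delta_j}y_{N_j}\le Y_j\,\frac{(C_1\delta)^{k_j}}{k_j!}\prod_{i=0}^{k_j-1}(N_{j-1}+2i)\le Y_j\,2^{N_{j-1}}(4C_1\delta)^{k_j}\;.
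\]
We fix $\delta$ so that $K_1^2(4C_1\delta)^{1/2}\le1/2$. Then \eqref{eq:trunc} is at most $Y_j^{1/2}(2K_1)^{N_{j-1}}2^{-k_j}$. Given $\eta>0$, we can choose $k_1,k_2,\dots$ successively so that the sum of these finitely many errors is at most $\eta$. The choice does not depend on $\lambda$, so Part 1 applies. We conclude that
\begin{equation}\label{eq:concl}
\limsup_{\lambda\to0}\big|\langle\Xi(t_*),F(0)\rangle-\langle\Xi(0),F(t_*)\rangle\big|\le\eta\;.
\end{equation}

\step{Part 3: Conclusion.} We have $A=W(G)$ with $G\in\cH_{n_0}$. By Lemma \ref{lem:gram} and Proposition \ref{prp:approx}(i),
\[
\langle\Xi(0),F(t_*)\rangle=\langle G,\mathfrak c^{\otimes n_0}F_{n_0}(t_*)\rangle+O(\lambda)\;.
\]
The main term does not depend on $\eta$. For $n_0=1$ it equals the integral in Theorem \ref{thm:life}, up to $O(\lambda)$. For $n_0=2$ it equals
\[
\int\frac{d\xi\,dp}{(2\pi)^6}\,\big(1-\gamma(p+\xi/R)\big)\gamma(p)\,\overline{\hat g^R(\xi,p)}\;\hat h_\tau^\lambda(\xi,p)\;.
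\]
By \eqref{eq:hconv}, this differs from the integral in \eqref{eq:main} by $o(1)$. Since $\eta$ is arbitrary, both theorems follow from \eqref{eq:concl}. \qed

\section{The A Priori Space-Time Bound}\label{sec:apriori}

In this section we prove Theorem \ref{thm:apriori}. The linear estimates are stated on the full tensor product $\fk^{\otimes n}$, and their constants do not depend on $n$.

\subsection{Dispersive and Smoothing Estimates}

\begin{lemma}[Dispersion]\label{lem:disp}
Let $\Phi$ be a smooth real function on $\R^3$ with $\operatorname{Hess}\Phi\ge1$ and with bounded derivatives of orders $2,\dots,6$. Let $a$ have bounded derivatives of orders $0,\dots,4$. Then, uniformly in $y,y'\in\R^3$ and $t\in\R$,
\begin{equation}\label{eq:disp}
\big\|\jp{x-y}^{-2}\,a(q)e^{it\Phi(q)}\,\jp{x-y'}^{-2}\big\|\le C\jp{t}^{-3/2}\;.
\end{equation}
Moreover, let $i,j,l$ be distinct legs. Let $M=\prod_kM_k(q_k)$, where $M_i=a\,e^{\pm ite}$ and $|M_k|\le1$ for $k\ne i$. The multipliers may depend on the types. Then
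\begin{equation}\label{eq:overlap}
\|w_{ij}\,M\,w_{il}\|\le C\jp{t}^{-3/2}\;.
\end{equation}
The constants depend only on the stated bounds on $\Phi$ and $a$.
\end{lemma}

\begin{proof}
Let $|t|\ge1$. The phase $\Phi(p)+x\cdot p/t$ has a unique critical point $p_0$, and its gradient has modulus at least $|p-p_0|$. In the integral defining the kernel of $a\,e^{it\Phi}$, the region $|p-p_0|\le|t|^{-1/2}$ contributes $O(|t|^{-3/2})$. On a dyadic shell $|p-p_0|\sim r$ we integrate by parts four times. This gives $Cr^3(|t|r^2)^{-4}$ for $r\le1$ and $Cr^3(|t|r)^{-4}$ for $r\ge1$. So the kernel is bounded by $C|t|^{-3/2}$, and \eqref{eq:disp} follows because $\jp{x}^{-2}\in L^2(\R^3)$. For $|t|\le1$ the claim is trivial.

In \eqref{eq:overlap}, the factor $M_j$ commutes with $w_{il}$, and every other $M_k$ with $k\ne i$ commutes with $w_{ij}$. We are left with $w_{ij}M_iw_{il}$. This is the operator in \eqref{eq:disp}, with $x_j$ and $x_l$ as parameters.
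\end{proof}

If two triples $\alpha,\alpha'$ share a leg $i$, we can pick $j\in\alpha$ and $l\in\alpha'$ such that $i,j,l$ are distinct. This includes the case $\alpha=\alpha'$. Hence, for $M$ as above,
\begin{equation}\label{eq:triples}
\|w_\alpha\,M\,w_{\alpha'}\|\le C\jp{t}^{-3/2}\;.
\end{equation}

\begin{lemma}[Smoothing]\label{lem:smooth}
Let each of $Y,Z$ be one of the operators $w_\alpha$, $c_{ij}$, and let $U(t)=e^{-it\cE}$. Then
\begin{equation}\label{eq:kato}
\|YU(t)F\|_{L^2_t(\R)}\le C\|F\|\;,\qquad\Big\|\int dt\,U(-t)ZG(t)\Big\|\le C\|G\|_{L^2(\R)}\;.
\end{equation}
If $I=[t_0,t_1]$ has length at most $\lambda^{-2}$, then
\begin{equation}\label{eq:ret}
\Big\|\int_{t_0}^tdt'\,YU(t-t')ZG(t')\Big\|_{L^2_t(I)}\le C|\log\lambda|\,\|G\|_{L^2(I)}\;.
\end{equation}
If $Y=w_\alpha$ and $Z=w_{\alpha'}$, then \eqref{eq:ret} holds without the logarithm.
\end{lemma}

\begin{proof}
The two bounds in \eqref{eq:kato} are dual to each other. By the $TT^*$ argument they hold whenever $\|YU(t)Y\|$ is integrable. For $Y=w_\alpha$ this is \eqref{eq:triples}. For $Y=c_{12}$ and legs of equal type, we fix the total momentum $P$ of the pair and apply \eqref{eq:disp} with $\Phi(q)=e(q)+e(P-q)$.

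For legs of opposite type, the phase in the fiber is $\pm(e(q+P)-e(q))$. Its derivative in the direction of $P$ has modulus at least $|P|$. Fix the component of $q$ orthogonal to $P$, and use the phase as the remaining integration variable. By Plancherel's theorem in $t$, the $L^2$ norm of $U(t)F$ over $\R_t$ times any plane orthogonal to $P$ is at most $C|P|^{-1/2}\|F\|$. We integrate over the planes against the weight, and obtain \eqref{eq:kato}.

For \eqref{eq:ret} we use the dyadic decomposition of \cite{CK}. Up to a strip $t-t'\le1$, the triangle $\{t'<t\}$ in $I\times I$ is the union of $O(|\log\lambda|)$ families of squares. Within each family, the squares have disjoint projections on both axes. By \eqref{eq:kato}, each family defines a bounded operator on $L^2(I)$. The strip contributes a bounded operator because $Y$ and $Z$ are bounded.

Finally, let $Y=w_\alpha$ and $Z=w_{\alpha'}$. If the triples intersect, we use \eqref{eq:triples} and Young's inequality. If they are disjoint, we argue as in \cite{IO}. Write $U=U'U''$, where $U'$ acts on the legs in $\alpha'$ and $U''$ on the others. For fixed $t$, the second bound in \eqref{eq:kato} gives
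\[
\Big\|\int_{t_0}^tdt'\,U'(t-t')w_{\alpha'}\big[w_\alpha U''(t-t')G(t')\big]\Big\|^2\le C\int_Idt'\,\|w_\alpha U''(t-t')G(t')\|^2\;.
\]
We integrate over $t$ and use the first bound in \eqref{eq:kato}.
\end{proof}

\begin{lemma}[Inhomogeneous Estimate]\label{lem:inhom}
Let $n\le n_*$, and let $I=[t_0,t_1]$ have length at most $\lambda^{-2}$. Suppose that $\Xi:I\to\fk^{\otimes n}$ is a mild solution of
\[
\partial_t\Xi=-i\cE\,\Xi+\lambda\,\cQ^*\Xi+\sum_\alpha w_\alpha G_\alpha+r\;.
\]
Let $d=\|\Xi(t_0)\|+\sum_\alpha\|G_\alpha\|_{L^2(I)}+\|r\|_{L^1(I)}$. Then, for all triples and pairs,
\[
\|w_\alpha\Xi\|_{L^2(I)}\le Cd\;,\qquad\|c_{ij}\Xi\|_{L^2(I)}\le C|\log\lambda|\,d\;.
\]
\end{lemma}

\begin{proof}
Let $z=\max_{i<j}\|c_{ij}\Xi\|_{L^2(I)}$, which is finite. We insert $\cQ^*=\sum c_{ij}\widetilde\cQ_{ij}^*c_{ij}$ in the Duhamel formula. We treat the initial datum and $r$ with \eqref{eq:kato} and Minkowski's inequality, and the other terms with \eqref{eq:ret}. This gives
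\[
z\le C|\log\lambda|\,(d+\lambda n^2z)\;,\qquad\|w_\alpha\Xi\|_{L^2(I)}\le Cd+C|\log\lambda|\,\lambda n^2z\;.
\]
Since $\lambda n^2|\log\lambda|^2\le\lambda|\log\lambda|^3$ is small, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:apriori}}

We may assume that $|I|=\lambda^{-2}$. For $n\ge3$ set $I_n=\|w_{123}\Xi_n\|_{L^2(I)}$.

\step{Part 1: The recursion.} Let $n\le n_*-2$. By \eqref{eq:vert} and duality, the last term of \eqref{eq:hier} is the antisymmetrization of $w_{123}G$, for a vector $G$ with $\|G(t)\|\le\lambda C^n$. Here we used \eqref{eq:Xibd} and $n\le n_*$. So $\Xi_n$ solves the equation of Lemma \ref{lem:inhom}, with
\[
\sum_\alpha\|G_\alpha(t)\|\le\lambda\,C^n\;,\qquad r=\lambda\,\cB^*\Xi_{n+2}\;.
\]
By \eqref{eq:vert} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:r}
\|r\|_{L^1(I)}\le Cn^2\,\lambda|I|^{1/2}\,I_{n+2}=Cn^2I_{n+2}\;.
\end{equation}
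We divide $I$ into at most $1+\|r\|_{L^1(I)}$ intervals $I'$, on each of which $\|r\|_{L^1(I')}\le1$. On each $I'$ we apply Lemma \ref{lem:inhom}. The initial datum is controlled by \eqref{eq:Xibd}, however many intervals precede $I'$. Therefore, for $n\ge3$,
\[
\|w_{123}\Xi_n\|_{L^2(I')}^2\le C^n\;.
\]
We sum these squares and use \eqref{eq:r}. The result is the inequality \eqref{eq:idea}:
\[
I_n^2\le C^n(1+I_{n+2})\;,\qquad3\le n\le n_*-2\;.
\]

\step{Part 2: Iteration.} Set $u_n=\log(1+I_n)$. We have shown that $u_n\le Cn+\frac12u_{n+2}$. Hence, as long as $n+2k\le n_*$,
\[
u_n\le C\sum_{j\ge0}2^{-j}(n+2j)+2^{-k}u_{n+2k}\le C(2n+4)+2^{-k}u_{n+2k}\;.
\]
By \eqref{eq:Xibd}, $I_{n+2k}\le C^{n_*}\lambda^{-1}$, so that $u_{n+2k}\le C|\log\lambda|$. For fixed $n$ and small $\lambda$ we can take $k\ge n_*/3$. Then $2^{-k}u_{n+2k}\le1$, and \eqref{eq:ap1} follows.

To prove \eqref{eq:ap2}, we apply Lemma \ref{lem:inhom} on the whole interval $I$. By \eqref{eq:r} and \eqref{eq:ap1}, we now know that $d\le C^n$. \qed

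\section{The Approximate Evolution}\label{sec:approx}

In this section we prove Proposition \ref{prp:approx}. Constants may depend on $n$ and $T$, and on $h$ if $n_0=2$, unless we say otherwise. The symbol $o(1)$ refers to $\lambda\to0$ and is uniform in $t\le T/\lambda^2$.

\subsection{The Collision Terms}

We first check that $\nu$ is bounded, together with each of its derivatives. In the variables $k=p_3-p_1$ and $k'=p_4-p_1$ we have $\Omega=-2k\cdot k'$ and $\cV=\hat V(k)-\hat V(k')$. Expand $\cV^2\Theta$. Each term, and each of its derivatives in $p_1$, is a translate in $(k,k')$ of a function that stays in a bounded subset of $\cS(\R^6)$ as $p_1$ varies. The quadratic form $k\cdot k'$ is non-degenerate. So the inner integral in \eqref{eq:nu} and its derivatives are $O(\jp{u}^{-3})$, which proves the claim. Note also that $\nu$ is even.

Let $\cE_0$ and $\cM_0$ be the operators $\cE$ and $\cM$ at $\lambda=0$, where $\gamma=f$. The operator $\cB$ does not depend on $\lambda$. We have $\|\cE-\cE_0\|+\|\cM-\cM_0\|\le C\lambda$ on $\cH_n$. Consider
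\[
\cM_0\,e^{iu\cE_0}\,\cB\qquad\text{on }\cH_1\text{ and on }\cH_2\;.
\]
In both cases, every triple on which $\cM_0$ acts contains a leg produced by $\cB$. By Lemma \ref{lem:vert} and \eqref{eq:triples}, the norm is $O(\jp{u}^{-3/2})$. On $\cH_1$, formula \eqref{eq:BM} gives the multiplier $-\frac12(2\pi)^{-6}\int\cV^2\Theta\,e^{iu(p_3^2+p_4^2-p_2^2)}$ for the type $+$, and its complex conjugate for the type $-$. Thus
\begin{equation}\label{eq:idnu}
\int_0^\infty du\,\cM_0\,e^{iu\cE_0}\,\cB\,e^{-iu\cE_0}=-\Gamma_1\qquad\text{on }\cH_1\;.
\end{equation}

On the subspace of $\cH_2$ with zero charge, the operator is a direct integral over the total momentum $P$. Its fibers $\Lambda_u(P)$ act on $L^2(\jp{p}^{-8}dp)$. They are strongly continuous in $P$, since the kernels of the three factors are continuous and have the uniform decay found in Lemma \ref{lem:vert}. In particular, $\|\Lambda_u(P)\|\le C\jp{u}^{-3/2}$ for every $P$.

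To compute $\Lambda_u(0)$, we use the notation of \eqref{eq:BM}, with sums in place of integrals. Let $h\in C_c^\infty(\R^3)$ and $\Delta h=h_1+h_2-h_3-h_4$. Then
\[
e^{iu\cE_0}\,\cB\sum_ph(p)\,\phi_p^+\phi_p^-=\frac i{4L^3}\sum_{p_1,p_2,p_3}\cV\,\Delta h\;e^{iu\Omega}\,\phi_3^+\phi_4^+\phi_2^-\phi_1^-\;.
\]
The operator $\cM_0$ acts on four triples. The two triples containing $\phi_3^+\phi_4^+$ together give
\[
-\frac1{2L^6}\sum_{p_1,p_2,p_3}\cV^2\,\Theta\,\Delta h\;e^{iu\Omega}\,\phi_1^+\phi_1^-\;.
\]
The other two give the same expression with $e^{-iu\Omega}$, after the exchange $(p_1,p_2)\leftrightarrow(p_3,p_4)$. Hence $\Lambda_u(0)h=-(2\pi)^{-6}\int dp_2\,dp_3\,\cV^2\Theta\cos(u\Omega)\,\Delta h$, and
\begin{equation}\label{eq:idL}
\int_0^\infty du\,\Lambda_u(0)=-\cL\;.
\end{equation}
This also shows that $\cL$ is bounded on $L^2(\jp{p}^{-8}dp)$.

\subsection{Separation of the Legs}

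Let $s_j(t)=\exp\big(it\sigma_je(q_j)-t\lambda^2\nu_{\sigma_j}(q_j)\big)$ and $S(t)=\prod_js_j(t)$. For $t\ge0$ these are contractions. For $t\le2T/\lambda^2$, the damping factor is an admissible amplitude $a$ in Lemma \ref{lem:disp}. By \eqref{eq:F},
\begin{equation}\label{eq:duh}
F_{n+2}(t)=\lambda\int_0^{t-t_{n+2}}du\,S(u)\,\cB F_n(t-u)\;.
\end{equation}
The operator $\cB$ is a finite linear combination of permutations of $b\otimes1$, and we estimate these terms one by one. We call the three legs produced by $b$ \emph{new}, and the other $n-1$ legs \emph{old}. The $TT^*$ argument and \eqref{eq:triples} give
\begin{equation}\label{eq:dualdamp}
\Big\|\int_0^{T/\lambda^2}du\,s_1(u)s_2(u)s_3(u)\,b\,G(u)\Big\|\le C\|G\|_{L^2}\;,
\end{equation}
where the new legs are $1,2,3$ and $G$ may have further legs. Inserting this in \eqref{eq:duh}, we obtain by induction that $\|F_n(t)\|\le C$.

The next lemma says that, once a branching has occurred, no two legs are close or will become close.

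\begin{lemma}[Separation]\label{lem:sep}
Let $n\ge3$, $i\ne j$, $t\le T/\lambda^2$ and $0\le v,v'\le2T/\lambda^2-t$. Then
\begin{equation}\label{eq:sep}
\big\|w_{ij}\,s_i(v)\,s_j(v')\,F_n(t)\big\|\le C\lambda\,\jp{\min(v,v')}^{-1/2}\;.
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction, using \eqref{eq:duh} for $F_{n+2}$. Suppose that $i$ or $j$ is new, say $i$. There is another new leg $l\notin\{i,j\}$, and $w_{il}^{-1}b$ is bounded. By \eqref{eq:overlap}, the contribution is at most
\[
C\lambda\int_0^\infty du\,\jp{u+v}^{-3/2}\le C\lambda\jp{v}^{-1/2}\;.
\]
For $n\le2$ there is at most one old leg, so this starts the induction.

Suppose that both legs are old. We apply \eqref{eq:dualdamp}, where $G(u)$ is $w_{ij}s_i(u+v)s_j(u+v')F_n(t-u)$, multiplied by the contractions $s_k(u)$ of the other old legs. By the induction hypothesis, $\|G(u)\|\le C\lambda\jp{\min(v,v')}^{-1/2}$. The length $T/\lambda^2$ of the interval of integration is compensated by the factor $\lambda$ in \eqref{eq:duh}.
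\end{proof}

\subsection{Proof of Proposition \ref{prp:approx}}

For $n\ge3$, part (i) follows from Lemma \ref{lem:sep} with $v=v'=0$. For $n=2$, the evolution commutes with $\xi$, and the total momentum is $\xi/R$. Hence
\[
\|c_{12}F_2(t)\|\le CR^{-1/2}\big\||\xi|^{1/2}h^R\big\|_{\mathfrak X}\le C\lambda\;.
\]

For (ii) and (iii), let $\cA$ be either $\cM$ or $\cB^*$, and let $\cA_0$ be its value at $\lambda=0$. In both cases the vertex acts on a triple $\alpha$ and contains a factor $w_\alpha$ on the right. We apply $\cA$ to \eqref{eq:duh} and distinguish the terms by the number of new legs in $\alpha$. We first assume $n\ne2$.

\step{No new leg.} The two vertices act on different legs, so we can apply \eqref{eq:dualdamp} after the vertex of $\cA$. By Lemma \ref{lem:sep}, for two old legs $i,j\in\alpha$, the contribution is at most
\[
C\lambda\bigg(\int_0^tdu\,\|w_{ij}s_i(u)s_j(u)F_n(t-u)\|^2\bigg)^{1/2}\le C\lambda^2|\log\lambda|^{1/2}\;.
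\]

\step{One new leg.} By \eqref{eq:triples}, the integrand in \eqref{eq:duh} is $O(\jp{u}^{-3/2})$. Since $\alpha$ contains two old legs, it is also $O(\lambda)$, by Lemma \ref{lem:sep}. The contribution is at most
\[
C\lambda\int_0^\infty du\,\min\big(\lambda,\jp{u}^{-3/2}\big)\le C\lambda^{4/3}\;.
\]

\step{Two new legs.} Again the integrand is $O(\jp{u}^{-3/2})$. Number the new legs as in \eqref{eq:b}. The triple $\alpha$ contains a new leg $l\in\{2,3\}$ and an old leg $j$. We claim that, uniformly in $y\in\R^3$,
\begin{equation}\label{eq:inout}
\big\|\jp{x_l-y}^{-2}\,s_l(u)\,b\,\jp{x-y}^2\big\|\le C\jp{u}^2\;,
\end{equation}
where $x$ is the position of the incoming leg. By translation invariance we may take $y=0$. In momentum space, $s_l(u)b$ maps $\varphi$ to $B(q_1,q_2,q_3)\,\varphi(q_1+q_2+q_3)$, where $B$ is the product of $s_l(u)$ and \eqref{eq:b}. The weight $\jp{x}^2$ acts on $\varphi(q_1+q_2+q_3)$ as $1-\Delta_{q_l}$. We move these derivatives to the left of $B$ by the Leibniz rule, where they are absorbed by $\jp{x_l}^{-2}$. The derivatives of $B$ up to order two are bounded by $C\jp{u}^2\jp{q_l}^2\jp{q_2+q_3}^{-10}\jp{q_3}^{-4}$. This is square integrable in $(q_2,q_3)$, and \eqref{eq:inout} follows.

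Let $i$ be the leg of $F_n$ on which $b$ acts. We use \eqref{eq:inout} with $y=x_j$, and then Lemma \ref{lem:sep} with $v=0$, $v'=u$. The integrand is at most
\[
C\jp{u}^2\,\|w_{ij}\,s_j(u)F_n(t-u)\|\le C\lambda\jp{u}^2\;.
\]
The contribution is therefore at most $C\lambda\int du\,\min(\lambda\jp{u}^2,\jp{u}^{-3/2})\le C\lambda^{8/7}$.

\step{Three new legs.} These are the fully contracted terms of $\cA S(u)\cB$. They define a one-leg operator, which is determined by its action on $\cH_1$. Let $\mathfrak a(u)$ be the restriction of $\cA S(u)\cB S(u)^{-1}$ to $\cH_1$, and let $\mathfrak a_j(u)$ be its copy on the leg $j$. The contribution is
\[
\lambda\int_0^{t-t_{n+2}}du\sum_{j=1}^n\mathfrak a_j(u)\,S(u)F_n(t-u)\;.
\]
By \eqref{eq:triples}, $\|\mathfrak a(u)\|\le C\jp{u}^{-3/2}$. For fixed $u$, the operator $\mathfrak a(u)$ converges in norm to $\mathfrak a^0(u)=\cA_0e^{iu\cE_0}\cB e^{-iu\cE_0}$. Moreover, $\|S(u)F_n(t-u)-F_n(t)\|\le C\lambda u$ by \eqref{eq:F}. We use dominated convergence, and add the three previous cases. With $\bar{\mathfrak a}=\int_0^\infty du\,\mathfrak a^0(u)$ we obtain
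\begin{equation}\label{eq:markov}
\Big\|\cA F_{n+2}(t)-\lambda\sum_{j=1}^n\bar{\mathfrak a}_jF_n(t)\Big\|\le\lambda\Big(o(1)+C\jp{t-t_{n+2}}^{-1/2}\Big)\;.
\end{equation}

\step{Proof of (ii).} For $\cA=\cM$ we have $\sum_j\bar{\mathfrak a}_j=-\Gamma_n$, by \eqref{eq:idnu}. Integrating \eqref{eq:markov} over $t$ proves (ii) for $n\ne2$.

For $n=2$ the two legs of $F_2$ are not separated, and the terms with two new legs survive. They are the gain terms of $\cL$. We keep all terms together, and write
\[
\cM F_4(t)=\lambda\int_0^tdu\,\cM S(u)\cB\;\iota\,h^\lambda_{\lambda^2(t-u)}\;.
\]
The operator $\cM S(u)\cB$ has norm $O(\jp{u}^{-3/2})$ on $\cH_2$, and for fixed $u$ it converges in norm to $\cM_0e^{iu\cE_0}\cB$. After conjugation by $\iota$, the latter acts as $\Lambda_u(\xi/R)$, which converges strongly on $\mathfrak X$ to $\Lambda_u(0)$. We saw before \eqref{eq:hconv} that $h^\lambda_\tau$ converges uniformly to a continuous curve in $\mathfrak X$. So the strong convergence is uniform in $t$, and we can replace $t-u$ by $t$ in the argument of $h^\lambda$. By dominated convergence and \eqref{eq:idL},
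\[
\|\cM F_4(t)+\lambda\Gamma_2F_2(t)\|\le\lambda\big(o(1)+C\jp{t}^{-1/2}\big)\;.
\]
This proves (ii) for $n=2$.

\step{Proof of (iii).} For $\cA=\cB^*$, the operator $\bar{\mathfrak a}$ depends only on $V$. Since $\operatorname{Re}\nu\ge0$, equations \eqref{eq:F} and \eqref{eq:markov} give, for $t>t_{n+2}$,
\[
\partial_t\|F_{n+2}\|^2\le2\lambda\operatorname{Re}\langle\cB^*F_{n+2},F_n\rangle\le\lambda^2\Big(2n\|\bar{\mathfrak a}\|\,\|F_n\|^2+o(1)+C\jp{t-t_{n+2}}^{-1/2}\Big)\;.
\]
We integrate from $t_{n+2}$ and take the upper limit as $\lambda\to0$, using Fatou's lemma and the bound $\|F_n\|\le C$. This proves (iii), with any $C_1\ge2\|\bar{\mathfrak a}\|$. \qed

\appendix

\section{Clustering of the Gibbs State}\label{app:cluster}

We prove Proposition \ref{prp:cluster}. For $\mu<0$, clustering at weak coupling can be obtained from Ginibre's loop expansion \cite{Gi}. To reach all $\mu$, we first expand $e^{-\beta H}$ in Ursell operators, as in \cite{LY}, and then treat the statistics by a Grassmann integral. Constants depend on $M$, $V$, $\beta$ and $\mu$.

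We use superstability \cite{Ru}, in the form
\begin{equation}\label{eq:super}
\sum_{1\le i<j\le n}V(x_i-x_j)\ge c\sum_{i,j=1}^n\jp{x_i-x_j}^{-4}-Cn\;,
\end{equation}
with distances taken on the torus. To check this, let $n_B$ be the numbers of points in small cubes $B$. The sum on the right is at most $C\sum_Bn_B^2$. If $V\ge0$ and $V(0)>0$, then $\sum_{i,j}V(x_i-x_j)\ge c\sum_Bn_B^2$ directly. If $\hat V\ge0$ and $\hat V(0)>0$, choose a Schwartz function $\chi\ge0$ with $\chi(0)>0$ and $|\hat\chi|^2\le\hat V$. Then $\sum_{i,j}V(x_i-x_j)\ge\int dx\,(\sum_i\chi(x-x_i))^2$, which gives the same bound.

\step{Part 1: Ursell operators.} Consider the operator $e^{-\beta(H-\mu n)}$ for $n$ distinguishable particles. We represent its kernel $(x;y)$ by the Feynman--Kac formula, with paths
\[
r_i(s)=x_i+\frac s\beta(y_i-x_i)+b_i(s)\;,\qquad0\le s\le\beta\;.
\]
Here the $b_i$ are independent Brownian bridges, and each $y_i$ is summed over its periodic images. Set $V_{ij}=\int_0^\beta ds\,V(r_i(s)-r_j(s))$, and let $G_\beta$ be the heat kernel on $\R^3$.

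By the Brydges--Kennedy--Abdesselam--Rivasseau formula \cite{BK,AR}, the operator is the sum over the partitions of $\{1,\dots,n\}$ of the tensor products of operators $U_{|B|}$, one for each block $B$. We have $U_1=e^{\beta(\Delta+\mu)}$ and
\begin{equation}\label{eq:ursell}
U_n(x;y)=\sum_{\text{images}}\prod_{i=1}^ne^{\beta\mu}G_\beta(y_i-x_i)\;\mathbb E\sum_{\mathcal T}\prod_{ij\in\mathcal T}(-\lambda V_{ij})\int dP_{\mathcal T}(\theta)\,e^{-\lambda\sum_{i<j}\theta_{ij}V_{ij}}\;.
\end{equation}
The last sum is over the $n^{n-2}$ trees on $\{1,\dots,n\}$, and $P_{\mathcal T}$ is a probability measure. Each matrix $\theta$ is a convex combination of matrices that equal $1$ if $i,j$ lie in the same block of some partition, and $0$ otherwise. Hence \eqref{eq:super} remains true with the weights $\theta_{ij}$ on both sides.

To estimate derivatives, we shift the $2n$ arguments by vectors $\zeta_1,\dots,\zeta_{2n}$. This shifts $r_i(s)-r_j(s)$ by a linear combination of four of these vectors. We replace $V$ by its Taylor polynomial $\widetilde V$ of order $4M$ in this shift. The derivatives at $\zeta=0$ of order at most $M$ in each $\zeta_k$ do not change, and the new expression is entire in $\zeta$. For complex $|\zeta_k|\le\rho\le1$ we have
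\[
|\widetilde V(x)-V(x)|\le C\rho\jp{x}^{-4}\;,\qquad|\widetilde V(x)|\le C\jp{x}^{-M-4}\;,
\]
and the shifted heat kernels are bounded by $CG_{2\beta}$. For a small fixed $\rho$, \eqref{eq:super} shows that the exponential in \eqref{eq:ursell} has modulus at most $C^n$. Cauchy's estimate costs another factor $C^n$.

The diameter of the $2n$ arguments is bounded by the sum of the lengths of the tree lines and of the diameters of the paths. The weight in $|\cdot|_M$ is thus bounded by a product over lines and paths. We integrate the points $x_i$ along the tree, and use that the diameters of the paths have finite moments. We find, for every $M$,
\begin{equation}\label{eq:Un}
|U_n|_M\le n!\,C^n\lambda^{n-1}\;,\qquad n\ge2\;.
\end{equation}

\step{Part 2: The Grassmann integral.} Let $\varrho=e^{-\beta(H-\mu\mathcal N)}$. By Part 1, its kernel between fermionic coherent states is
\[
\exp\sum_{n\ge1}\mathcal U_n\;,\qquad\mathcal U_n=\frac1{n!}\int dx\,dy\,U_n(x;y)\prod_{i=1}^n\bar\psi_{x_i}\psi_{y_i}\;.
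\]
We apply the coherent state formula for the trace to $a^*\cdots a^*\varrho\,a\cdots a$. It shows that the anti-normally ordered correlation functions of $\omega$ are, up to signs, the moments of the normalized Grassmann measure
\[
\frac1Z\,e^{\mathcal U}d\mu_{\mathsf C}\;,\qquad\mathcal U=\sum_{n\ge2}(-1)^n\mathcal U_n\;,\qquad\mathsf C=(1+U_1)^{-1}=1-f\;.
\]
Here $\mu_{\mathsf C}$ is Gaussian with covariance $\mathsf C$.

To deal with finitely many variables, we first replace every $U_n$ by $\chi_\Lambda^{\otimes n}U_n\chi_\Lambda^{\otimes n}$, where $\chi_\Lambda$ is a smooth momentum cutoff. This is the same as multiplying $\varrho$ on both sides by the second quantized cutoff. The bounds below are uniform in the cutoff. As it is removed, the correlation functions converge, because the regularized $\varrho$ converges in trace norm.

Passing from anti-normal to normal order affects only the two-point cumulant. Let
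\[
\mathcal W(\varphi)=\log\int d\mu_{\mathsf C}(\psi)\,e^{\mathcal U(\psi+\varphi)}\;.
\]
Completing the square, we see that $\kappa_j-\delta_{j1}\kappa_1^0$ is, up to a sign, $(j!)^2\,\mathsf C^{\otimes2j}$ applied to the antisymmetrized coefficient of degree $2j$ in $\mathcal W$.

\step{Part 3: Convergence.} Let $D=(1-\Delta)^M$, and change variables to $\psi'=D^{-1}\psi$ and $\varphi'=D^{-1}\varphi$. The kernels become $U_n'=D^{\otimes2n}U_n$. By \eqref{eq:Un} with $2M$ in place of $M$, they satisfy the same bound in the norm $|\cdot|_M'$, defined as $|\cdot|_M$ but without derivatives. The covariance becomes $\mathsf C'=D^{-2}\mathsf C\ge0$. It satisfies $\mathsf C'(0)\le C$ and $|\mathsf C'|_M'\le C$.

We expand $\mathcal W$ in truncated expectations, and use the fermionic tree formula together with the Gram inequality \cite{Le,GM}. This gives the following bound. The truncated expectation of $k$ monomials with $m_1,\dots,m_k$ fields is at most
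\[
\mathsf C'(0)^{\frac12\sum_im_i-(k-1)}\sum_{\mathcal T}\prod_{l\in\mathcal T}|\mathsf C'(l)|\;,
\]
where $\mathcal T$ runs over the sets of $k-1$ contractions that connect the monomials. By Cayley's formula there are at most $k!\prod_i4^{m_i}$ such sets. A monomial of degree $2n$ can be split into fields $\psi'$ and $\varphi'$ in $4^n$ ways. As in Part 1, we distribute the weight over the lines and the monomials, and integrate along the tree. The factor $k!$ cancels against the factor $1/k!$ of the expansion.

Denoting by $\mathcal W_j'$ the coefficient of degree $2j$ in the variables $\varphi'$, we obtain
\[
\sum_{j\ge1}|\mathcal W_j'|_M'\le\sum_{k\ge1}\bigg(\sum_{n\ge2}C^n\frac{|U_n'|_M'}{n!}\bigg)^k\le\sum_{k\ge1}(C\lambda)^k\le2C\lambda
\]
for small $\lambda$. The series represents $\mathcal W$, as one sees by replacing $\mathcal U$ with $z\,\mathcal U$ and continuing analytically from $z=0$ to $z=1$.

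Finally, for $|\alpha|\le M$ the operator $\partial^\alpha\mathsf CD^{-1}$ is the convolution with an integrable function that has finite moments. Applying it in each of the $2j$ variables, we conclude that $|\kappa_j-\delta_{j1}\kappa_1^0|_M\le\lambda\,C^j(j!)^2$. \qed

\end{document}
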